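\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\usepackage[utf8]{inputenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Pro}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Dcal}{\mathscr{D}}
\newcommand{\Ecal}{\mathscr{E}}
\newcommand{\Hcal}{\mathscr{H}}
\newcommand{\Mcal}{\mathscr{M}}
\newcommand{\Ncal}{\mathscr{N}}
\newcommand{\Ocal}{\mathscr{O}}
\newcommand{\Pcal}{\mathscr{P}}
\newcommand{\Zcal}{\mathscr{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}

\begin{document}
\title[Random polynomial injections]{Random polynomial injections and the Bombieri--Lang conjecture}
\author{Claude}
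\date{Autonomous unpublished manuscript}

\begin{abstract}
We deduce from the Bombieri--Lang conjecture, proofs of which have recently been announced, that over any number field almost all polynomials in $n$ variables of degree $d\ge 2n+O(n^{2/3})$ are injective on rational points, and that $x^9+\gamma y^9$ is injective on $\Q\times\Q$ for almost all integers $\gamma$. We also deduce the conjecture of Poonen and Voloch that almost all forms in $n$ variables have no non-trivial zero, in the asymptotically optimal range $d\ge n+O(n^{2/3})$. The proofs combine a quantitative Hilbert irreducibility theorem for arbitrary families of varieties with an unconditional theorem on the subvarieties of generic hypersurfaces.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}
Friedman asked whether some polynomial induces an injection $\Q\times\Q\to\Q$, and Zagier proposed $x^7+3y^7$ as a candidate \cite{Cornelissen}. Behind the question lies a much stronger expectation, recorded by Poonen \cite{Poonen}: \emph{most} sufficiently complicated polynomials should be injective. We prove this expectation under the Bombieri--Lang conjecture in its weak form:
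\begin{itemize}
\item[(BL)] \emph{The rational points of a variety of general type over a number field are not Zariski dense.}
\end{itemize}
Throughout, fields have characteristic $0$, varieties are geometrically integral, and varieties of general type have positive dimension. Proofs of (BL) were announced in December 2026 by Alp\"oge and by OpenAI \cite{OpenAI}; see the account in \cite{Desai}. We have not checked them, so we keep (BL) as an explicit hypothesis. If either is correct, all our results are unconditional.

Let $k$ be a number field with ring of integers $O_k$, and fix a norm on $O_k^m\otimes\R$. A subset of $O_k^m$ is \emph{sparse} if, for some $\epsilon>0$, it has $O(B^{m[k:\Q]-\epsilon})$ elements of norm at most $B$. By \emph{almost all} we mean all outside a sparse set. Polynomials are identified with their vectors of coefficients.

\begin{theorem}\label{ThmInj}
Assume (BL). Let $n\ge2$, put $R=\lceil n^{1/3}\rceil$, and let
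$$d\ge\min\{6n+1,\ 2n+30R^2\}.$$
\begin{itemize}
\item[(i)] For almost all forms $F\in O_k[x_1,\dots,x_n]$ of degree $d$, every solution of $F(P)=F(Q)$ with $P,Q\in k^n$ satisfies $P=\zeta Q$ for some $\zeta\in k$ with $\zeta^d=1$.
\item[(ii)] Almost all polynomials in $O_k[x_1,\dots,x_{n-1}]$ of degree at most $d$ are injective on $k^{n-1}$.
\end{itemize}
\end{theorem}

The main term $2n$ should be optimal. Indeed, for $d<2n$ and $F$ non-singular, $F(x)=F(y)$ defines a smooth Fano hypersurface with a rational point, whose rational points are expected to be dense. For polynomials of Zagier's shape we obtain the following.

\begin{theorem}\label{ThmZagier}
Assume (BL). Let $d\ge9$ and suppose that $k$ contains no $d$-th root of unity other than $1$. Then $x^d+\gamma y^d$ is injective on $k\times k$ for almost all $\gamma\in O_k$.
\end{theorem}

Poonen and Voloch \cite{PV} conjectured that for $d>n$ the forms of degree $d$ in $n$ variables with a non-trivial rational zero have density $0$. We obtain this for all plane curves and surfaces in their range, and asymptotically in every dimension.

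\begin{theorem}\label{ThmZeros}
Assume (BL). Let $d>n\ge2$, put $R=\lceil n^{1/3}\rceil$, and suppose that
$$d\ge\min\{2n-3,\ n+9R^2\}.$$
Then almost all forms in $O_k[x_1,\dots,x_n]$ of degree $d$ have no non-trivial zero in $k^n$.
\end{theorem}

These theorems are derived in Section \ref{SecApp} from two results. One is Theorem \ref{ThmGeneric}, which is geometric and unconditional. The other is a general specialization theorem. Call a finitely generated field extension $M/L$ \emph{null} if $L$ is algebraically closed in $M$ and no intermediate field is the function field of a variety of general type over $L$.

\begin{theorem}\label{ThmMain}
Assume (BL). Let $\pi:Y\to\A^m_k$ be a morphism of finite type. If the generic fibre of $\pi$ has no point over any null extension of $k(\A^m)$, then $\pi(Y(k))\cap O_k^m$ is sparse.
\end{theorem}

\begin{corollary}\label{CoroCurves}
Assume (BL). Let $\pi:Y\to\A^m_k$ be a morphism of varieties whose generic fibre is a smooth projective curve of genus at least $2$. For almost all $u\in O_k^m$, every $k$-rational point of $\pi^{-1}(u)$ is the value at $u$ of a rational section of $\pi$.
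\end{corollary}

Our ranges fall short of the expected ones, $d>2n$ and $d>n$, by $O(n^{2/3})$. The results are not effective, and they do not decide the case of $x^7+3y^7$.

\subsection{Previous work}
Cornelissen \cite{Cornelissen} related Friedman's question to the $4$-term $abc$ conjecture. Poonen \cite{Poonen} showed that (BL) for surfaces gives an injective polynomial. His polynomial is a composition tailored to an unknown exceptional set, and its degree is not controlled. Pasten \cite{Pasten}, whose paper is our starting point, proved unconditionally that for $d$ as in Theorem \ref{ThmZagier} the polynomials $x^d+\gamma y^d$ give injections on open subsets of squares of elliptic curves.

The closest predecessor of Theorem \ref{ThmMain} is due to Bresciani \cite{Bresciani}, who completed a strategy proposed by Tao. He considers families over $\Pro^1$ without sections, such that all subvarieties of the geometric generic fibre are of general type, and deduces from (BL) that \emph{some} fibre has no rational point. The idea of pulling back along a cover of large degree comes from there. We use (BL) through the uniformity principle of Caporaso--Harris--Mazur, Abramovich and Abramovich--Voloch \cite{CHM,Abramovich,AV}. The new point is Theorem \ref{ThmPull}, which controls the \emph{subvarieties} of a generic pull-back. Its proof adapts the variational method of Clemens, Ein and Voisin \cite{Clemens,Ein,Voisin}. Vojta's height inequality, also announced in \cite{OpenAI}, is not needed.

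The variational method shows that all positive-dimensional subvarieties of a very general hypersurface are of general type when $d$ is about $2n$. Below this range there are lines, and other ideas are required. In Section \ref{SecGeneric} we add variables, following the Grassmannian technique of Riedl and Yang \cite{RY}. Our Lemma \ref{LemmaUp} is close in spirit to the clustered families of Coskun and Riedl \cite{CR}, who obtained geometric results of Lang type for $d$ about $3n/2$. We reach $n+O(n^{2/3})$ by playing this technique against a Harder--Narasimhan filtration.

\subsection{Additional motivation}
Theorem \ref{ThmZeros} and Corollary \ref{CoroCurves} belong to arithmetic statistics. By Poonen--Voloch \cite{PV} and Browning--Le Boudec--Sawin \cite{BLS}, a positive proportion of the integral forms of degree $d<n$ in $n\ge5$ variables have a non-trivial rational zero. So the main term in Theorem \ref{ThmZeros} cannot be improved. For hyperelliptic curves of odd degree, Poonen and Stoll \cite{PS} showed unconditionally that the proportion with only the obvious rational point tends to $1$ with the genus. Corollary \ref{CoroCurves} gives proportion $1$ in each fixed genus.

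\section{Canonical divisors of moving subvarieties}\label{SecMoving}

For divisor classes, $A\ge B$ means that $A-B$ is linearly equivalent to an effective divisor. We abbreviate ``simple normal crossings'' to snc. The following form of the variational method will be used four times.

Let $L/\kappa$ be a finitely generated extension. Let $X$ be a smooth projective variety over $\kappa$ with an snc divisor $E$, possibly empty, and let $S$ be a smooth projective variety over $L$. Let $\phi:S\to X$ be a dominant $\kappa$-morphism such that $S\to X_L$ is generically finite onto its image and $E_S=\phi^{-1}(E)_{\rm red}$ is snc. Put $c=\dim X-\dim S$. Let $\Lambda\subseteq\Omega_{L(S)/\kappa}$ be the intersection of the $L(S)$-spans of $\Omega_{L/\kappa}$ and $\phi^*\Omega_{X/\kappa}$.

\begin{lemma}\label{LemmaAdj}
Let $\Ncal\subseteq\Omega_{L/\kappa}\otimes\Ocal_S$ be a saturated subsheaf of rank $c_0$ whose generic fibre lies in $\Lambda$, and let $\Mcal\subseteq\mathrm{Der}_\kappa(L)\otimes\Ocal_S$ be its annihilator. Let $A$ be a divisor such that $\Mcal(A)$ is generically generated by global sections. Then $c_0\le c$ and
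$$K_S+E_S\ \ge\ \phi^*(K_X+E)-c_1(\Ncal)-(c-c_0)A.$$
\end{lemma}

\begin{proof}
Consider the exact sequence
$$0\to\Omega_{L/\kappa}\otimes\Ocal_S\to\Omega_{S/\kappa}(\log E_S)\to\Omega_{S/L}(\log E_S)\to0.$$
At the generic point, $\phi^*\Omega_{X/\kappa}$ injects into the middle term and surjects onto the last one, so $\dim\Lambda=c$. Pull back top logarithmic forms from $X$ and project to the last graded piece of the exterior power of the sequence. This gives a map
$$\phi^*\Ocal(K_X+E)\to\Ocal(K_S+E_S)\otimes\textstyle\bigwedge^c\Omega_{L/\kappa}$$
whose generic image is spanned by $\det\Lambda$. Outside codimension $2$ the sheaf $\Ncal$ is a subbundle, and the map takes values in the subbundle $\Ocal(K_S+E_S)\otimes\det\Ncal\otimes\bigwedge^{c-c_0}\Mcal^\vee$. Contraction with $c-c_0$ suitable sections of $\Mcal(A)$ gives the required non-zero section.
\end{proof}

\begin{lemma}\label{LemmaNull}
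\begin{itemize}
\item[(a)] Subextensions of null extensions are null, and so are extensions $L(z)/L$ with $z$ a tuple of variables.
\item[(b)] If $M/L$ is null and $z$ is a tuple of variables over $M$, then $M(z)/L(z)$ is null.
\item[(c)] If $M/L$ and $L/\kappa$ are null, then so is $M/\kappa$.
\end{itemize}
\end{lemma}

\begin{proof}
Item (a) and the conditions on algebraic closure are clear. For (b), a dominant rational map over $L(z)$ from a model of $M$ to a variety of general type specializes to one over $L$ at a general value of $z$.

For (c), suppose that $\kappa(X)\subseteq M$ with $X$ smooth, projective and of general type over $\kappa$. Then $\kappa(X)\not\subseteq L$. So the compositum $L\cdot\kappa(X)$ has a smooth projective model $S$ of positive dimension over $L$, with a morphism $\phi:S\to X$ as above. Lemma \ref{LemmaAdj} with $\Ncal=0$ and $A=0$ gives $K_S\ge\phi^*K_X$, which is big. This contradicts the nullity of $M/L$.
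\end{proof}

For the rest of this section, $\pi:Y\to\Pro^m$ is a morphism of smooth projective varieties over $\bar k$ whose generic fibre is a variety of general type of dimension $r$. Let $H=\Pro^m-\A^m$, and suppose that $E=\pi^{-1}(H)_{\rm red}$ is snc. \emph{We assume that $Y$ has no dominant rational map to a variety of general type.}

\begin{theorem}\label{ThmPull}
There is an integer $D\ge1$ with the following property. Let $L$ be an extension of $\bar k$, and let $\tau\in L[t]^m$ be a tuple of polynomials of degree $D$ whose coefficients are algebraically independent over $\bar k$. Let $S\subseteq(Y\times\A^1)_L$ be a subvariety of positive dimension on which $\pi(y)=\tau(t)$. If the morphism of schemes $S\to Y$ is dominant, then $S$ is of general type.
\end{theorem}

We first need a positivity statement. A divisor on a variety over $\Pro^m$ is \emph{negligible} if its image in $\Pro^m$ has codimension at least $2$.

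\begin{lemma}\label{LemmaBig}
There is an effective negligible divisor $\Gamma$ such that $K_Y+E+m\pi^*H+\Gamma$ is big.
\end{lemma}

\begin{proof}
We may work over $\C$. We use two theorems of Cao and P\u aun. Let $p:X\to\Pro^m$ be a surjective morphism of smooth projective varieties with connected fibres, and suppose that $\Ecal=p_*\omega_{X/\Pro^m}^{\otimes l}\ne0$.
\begin{itemize}
\item[(1)] We have $\deg\Ecal\ge0$. If $\deg\Ecal=0$, then $\Ecal$ is a Hermitian flat vector bundle, hence trivial; see \cite[Theorem 5.2]{CP} and \cite[Corollary 27.2]{HPS}.
\item[(2)] The class $K_{X/\Pro^m}+\Gamma'-\epsilon\,p^*\det\Ecal$ is pseudo-effective for some $\epsilon>0$ and some effective negligible $\Gamma'$; see \cite[Theorem 3.4]{CP}. (The normal crossings hypothesis there is arranged by blowing up, which only affects $\Gamma'$.)
\end{itemize}

Fix $l$ such that the $l$-canonical map of the generic fibre of $\pi$ is birational. Let $U\subseteq\Pro^m$ be a dense open set over which $\pi$ is smooth and $\pi_*\omega_{Y/\Pro^m}^{\otimes l}$ is locally free and compatible with base change. Choose coordinates so that $H=\{x_0=0\}$ and the hyperplanes $\{x_i=0\}$ with $i\ge1$ meet $U$. Let $\Delta$ be the sum of the latter hyperplanes. Let $e$ be a common multiple of the multiplicities of $\pi^*H$, and let $\beta:\Pro^m\to\Pro^m$ raise the coordinates to the $e$-th power. Let $\pi':Y'\to\Pro^m$ be a resolution of the main component of the base change of $\pi$ by $\beta$, with its morphism $\psi:Y'\to Y$. Put $\Ecal_j=\pi'_*\omega_{Y'/\Pro^m}^{\otimes jl}$; these sheaves do not depend on the resolution.

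Suppose that every $\Ecal_j$ has degree $0$. By (1) they are trivial, so the maps $\Sym^j\Ecal_1\to\Ecal_j$ are constant. Hence the sections of $\Ecal_1$ map the general fibres of $\pi'$ birationally onto one fixed variety $X$, which is of general type. The Galois group $\mu_e^m$ of $\beta$ acts on these sections. Its $i$-th factor fixes a point of $\beta^{-1}(U)$ and acts trivially on the fibre of $\Ecal_1$ there, so it acts trivially on $H^0(\Ecal_1)$. Thus $Y'\dashrightarrow X$ factors through $Y$, contrary to our assumption.

So some $\Ecal_j$ has positive degree. The class $K_{Y'/\Pro^m}+a\pi'^*H$ is big for large $a$. Taking a convex combination with the class in (2), we find that $K_{Y'/\Pro^m}+\Gamma'$ is big.

We have $\beta^*(K_{\Pro^m}+H+\Delta)=K_{\Pro^m}+H+\Delta$. Therefore $K_{Y'/\Pro^m}-\psi^*(K_Y+E+m\pi^*H)$ is the class of the divisor
$$\big(K_{Y'}+\pi'^*(H+\Delta)\big)-\psi^*\big(K_Y+E+\pi^*\Delta\big).$$
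Consider a prime divisor of $Y'$ that is neither negligible nor $\psi$-exceptional. If it does not lie over $H\cup\Delta$, then $\psi$ is generically \'etale along it. If it does, then $\pi'^*(H+\Delta)$ is reduced along it and $E+\pi^*\Delta$ is reduced along its image, by the choice of $e$ and $\Delta$. In both cases its coefficient is $0$ by the Hurwitz formula. Since $\psi_*$ preserves bigness, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPull}]
Put $J=K_Y+E+m\pi^*H$. By Lemma \ref{LemmaBig} we have $l(J+\Gamma)\ge A+\pi^*H$ for some $l\ge1$ and some ample $A$. We take $D=l(r+2)+1$.

We may assume that $L/\bar k$ is finitely generated. After translating $t$ by a new variable, we may also assume that $S\to Y\times\A^1$ is dominant. Replace $S$ by a smooth projective model with a morphism $\phi=(y,t):S\to Y\times\Pro^1$, such that $G=t^*\infty$ has snc support. Then $y^*\pi^*H=DG$. So the reduced inverse image $E_S$ of $(E\times\Pro^1)+(Y\times\infty)$ satisfies $E_S\le G$.

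Write $\tau_i=\sum_ja_{ij}t^j$. The forms $\sum_jt^j\,da_{ij}=d\pi_i(y)-\tau_i'(t)\,dt$ lie in $\Lambda$, and they span a subbundle $\Ncal\simeq\Ocal(-DG)^{m}$. Extend the $a_{ij}$ to a transcendence basis of $L$. The annihilator $\Mcal$ is spanned by the elements $\partial/\partial a_{i,j+1}-t\,\partial/\partial a_{ij}$ and by the derivations of $L$ that kill all the $a_{ij}$. So $\Mcal(G)$ is generically generated by global sections. As $c-m\le r$, Lemma \ref{LemmaAdj} gives
$$K_S+G\ \ge\ y^*(K_Y+E)-G+mDG-rG\ =\ y^*J-(r+1)G.$$
The curve $\tau(\Pro^1)$ avoids $\pi(\Gamma)$ because $\tau$ is generic, so $y^*\Gamma=0$. Since $y$ is dominant, we get $lK_S\ge y^*A+G$, which is big.
\end{proof}

\section{The generic form over null extensions}\label{SecGeneric}

Fix $d>n\ge2$ and put $R=\lceil n^{1/3}\rceil\ge2$. Let $W_1\subset W_2\subset\cdots$ be the standard vector spaces, with bases $e_1,e_2,\dots$. Let $V_N$ be the affine space over $k$ of forms of degree $d$ on $W_N$, so that $V_N^\vee=\Sym^dW_N$. Put $k_N=k(V_N)$, and let $f\in V_n(k_n)$ be the generic form.

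\begin{theorem}\label{ThmGeneric}
Let $M/k_n$ be a null extension.
\begin{itemize}
\item[(i)] If $d\ge\min\{2n-3,\,n+9R^2\}$, then $f$ has no non-trivial zero in $M^n$.
\item[(ii)] If $d\ge\min\{6n+1,\,2n+30R^2\}$ and $f(P)=f(Q)$ with $P,Q\in M^n$, then $P=\zeta Q$ with $\zeta^d=1$.
\end{itemize}
\end{theorem}

We will show that a counterexample produces a linear subspace on which $f$ is very special, and that no such subspace exists.

The \emph{locus} of a point with coordinates in an extension of $k$ is its Zariski closure over $k$. A \emph{null frame} of length $q$ is a linearly independent tuple $v=(v_1,\dots,v_q)$ in $M^n$, for some null extension $M/k_n$. Its span is a \emph{null subspace}. By Lemma \ref{LemmaNull} we may freely adjoin variables to $M$. Put $f_v=f(\sum x_iv_i)\in V_q(M)$.

A \emph{generic basis} of a null subspace $\Pi$ is obtained from any basis by a matrix of $q^2$ new variables. For such a basis $v$, the locus $\Dcal(\Pi)\subseteq V_q$ of $f_v$ is a $\GL_q$-stable variety. We denote its codimension by $\delta(\Pi)$.

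Given a null frame $v$ of length $q$, we now pass to more variables. Let $U_N\subseteq\GL_N$ be the group fixing $e_1,\dots,e_q$. Let $g\in\GL_n$ be generic over $M$ subject to $ge_i=v_i$ for $i\le q$, and let $Z_n\subseteq V_n$ be the locus of $f\circ g$. It is $U_n$-stable, so the condition $F|_H\in Z_n$ makes sense for any $n$-dimensional space $H\supseteq W_q$. For $N\ge n$ put
$$Z_N=\{F\in V_N:\ F|_H\in Z_n\text{ for some }n\text{-dimensional }H\text{ with }W_q\subseteq H\subseteq W_N\}.$$
This set is closed. It equals $U_N\cdot\{F:F|_{W_n}\in Z_n\}$, so it is irreducible and $U_N$-stable. Let $c_N$ be its codimension, and put
$$\Zcal_N=\{(F\circ h^{-1},he_1,\dots,he_q):\ F\in Z_N,\ h\in\GL_N\}\subseteq V_N\times W_N^q.$$
The variety $\Zcal_N$ also has codimension $c_N$.

\begin{lemma}\label{LemmaBasic}
\begin{itemize}
\item[(a)] The variety $\Zcal_N$ dominates $V_N$, and $k(\Zcal_N)/k_N$ is null.
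\item[(b)] The sequence $c_N$ is non-increasing, and $c_n\le qn-\mathrm{trdeg}(k_n(v)/k_n)$.
\item[(c)] Let $v$ be a generic basis of $\Pi$. Then $Z_N$ is stable under the stabilizer of $W_q$, it is contained in $\{F:F|_{W_q}\in\Dcal(\Pi)\}$, and $\delta(\Pi)\le c_N\le c_n\le q(n-q)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F_0$ be the generic extension of $f\circ g$ to $W_N$, and let $h\in\GL_N$ be generic. Put $F=F_0\circ h^{-1}$ and $\iota=h\circ g^{-1}:W_n\to W_N$. Then $(F,\iota v)$ is a generic point of $\Zcal_N$. The map $\iota$ is generic over $M$, and $F$ is the generic solution of the linear equations $F\circ\iota=f$. Hence $k(\iota,F)=k_n(z)$ with $z$ a tuple of variables over $M$, and $(\iota,F)$ is a generic point of $\mathrm{Hom}(W_n,W_N)\times V_N$. By Lemma \ref{LemmaNull}, $M(z)$ is null over $k(F)=k_N$. This proves (a).

For (b), note that $Z_{N+1}$ contains the inverse image of $Z_N$, and that $v$ lies in the generic fibre of $\Zcal_n$, which has dimension $qn-c_n$. Item (c) follows from (b) and the definitions.
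\end{proof}

The next two lemmas respectively enlarge and shrink a null subspace.

\begin{lemma}\label{LemmaUp}
Let $v$ be a null frame of length $q$. Suppose that $N\ge n+2R^2+R$ and $c_n-c_N<2n$. Then there is a null subspace $\Pi'$ of dimension $q+u$, with $u\ge0$, such that
$$\delta(\Pi')\ \ge\ c_N+u(N-2R-2q+2)-q^2.$$
If $v$ is a generic basis of a null subspace, the term $-q^2$ can be omitted.
\end{lemma}

\begin{proof}
For $j>n$ put $\rho_j=c_{j-1}-c_j\ge0$. Let $I_j$ be the variety of pairs $(F,H)$, where $F\in V_j$ and $H\supseteq W_q$ is a hyperplane of $W_j$ with $F|_H\in Z_{j-1}$. It is irreducible and maps onto $Z_j$. So for general $F\in Z_j$, the fibre $\Hcal(F)\subseteq\Pro^{j-q-1}$ has pure dimension $h=j-q-1-\rho_j$.

\emph{Step 1: the sequence $\rho_j$ is non-increasing.} Let $j\ge n+2$. By the same count, the subspaces $H'\supseteq W_q$ of codimension $2$ with $F|_{H'}\in Z_{j-2}$ form a non-empty closed family of dimension
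$$2(j-q-2)-\rho_j-\rho_{j-1}=2h-2-(\rho_{j-1}-\rho_j).$$
The hyperplanes through such an $H'$ form a line in $\Hcal(F)$. Since two points determine a line, an $h$-dimensional projective variety contains at most a $(2h-2)$-dimensional family of lines, with equality only for a linear space. Thus $\rho_{j-1}\ge\rho_j$.

If $\rho_{j-1}=\rho_j$, then some component of $\Hcal(F)$ is a linear space all of whose lines come from such $H'$. The same then holds for every component, because the irreducibility of $I_j$ makes the components of the geometric generic fibre conjugate.

Now $(N-R-n)\rho_{N-R}\le c_n-c_N<2R^3$, so $\rho_{N-R}<R$. Hence we can fix $j$ with $N-R<j\le N$ and $\rho_{j-1}=\rho_j=u<R$. For general $(F,H)\in I_j$, the point $H$ lies on a unique component of $\Hcal(F)$. This component consists of the hyperplanes containing a certain subspace $T(F,H)\supseteq W_q$ of dimension $q+u$.

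Let $\widetilde Z$ be the closure of the set of pairs $(F,T(F,H))$ in the product of $V_j$ with the Grassmannian of such subspaces. It is irreducible, $U_j$-stable and generically finite over $Z_j$. Its codimension is therefore $c_j+u(j-q-u)$.

\emph{Step 2: membership of $(F,T)$ in $\widetilde Z$ depends only on $F|_T$.} Let $(F,H)\in I_j$ be general, so that $F|_H$ is general in $Z_{j-1}$. By Step 1, all hyperplanes of $H$ containing $T(F,H)$ belong to $\Hcal(F|_H)$. They form a linear space of codimension $u=\rho_{j-1}$, hence a component of $\Hcal(F|_H)$. So $T(F,H)$ takes finitely many values, and is thus constant, as $F$ varies with $H$ and $F|_H$ fixed.

It follows that $(F+xG,T)\in\widetilde Z$ for general $(F,T)\in\widetilde Z$, a general linear form $x$ vanishing on $T$, and a general form $G$ of degree $d-1$. Such tuples form an irreducible family and $\widetilde Z$ is closed, so this holds for all of them. By iteration, we may add to $F$ any form vanishing on $T$, as claimed.

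The group $U_j$ is transitive on the Grassmannian. Hence the fibre of $\widetilde Z$ over $W_{q+u}$ is the inverse image of a $U_{q+u}$-stable closed set $\Dcal'\subseteq V_{q+u}$ of codimension $c_j+u(j-q-u)$. Since $U_{q+u}$ has codimension $q^2+qu$ in $\GL_{q+u}$, the set $\GL_{q+u}\cdot\Dcal'$ has codimension at least
$$c_j+u(j-2q-u)-q^2\ \ge\ c_N+u(N-2R-2q+2)-q^2.$$
If $v$ is a generic basis, then $\Dcal'$ is stable under the stabilizer of $W_q$, which has codimension $qu$, and the term $-q^2$ disappears.

\emph{Step 3: return to $n$ variables.} Let $F_0$ be the generic extension of $f\circ g$ to $W_j$. It is defined over a purely transcendental extension $M'$ of $M$. The $U_j$-translates of the locus of $(F_0,W_{j-1})$ cover $I_j$. So this pair is general in the above sense, and $T=T(F_0,W_{j-1})$ is defined over $M'$. The hyperplanes containing $W_n$ form an irreducible subset of $\Hcal(F_0)$ through $W_{j-1}$. They all contain $T$, so $T\subseteq W_n$. Then $\Pi'=gT$ is a null subspace, and $\Dcal(\Pi')$ lies in the closure of $\GL_{q+u}\cdot\Dcal'$.
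\end{proof}

Let $w(q,\delta)$ be the least possible sum of the degrees of $\delta$ distinct monomials in $q-1$ variables.

\begin{lemma}\label{LemmaDown}
Let $v$ be a generic basis of a null subspace $\Pi$ of dimension $q\ge2$, and put $\delta=\delta(\Pi)$. Suppose that for some $N>n$ we have
$$c_N=\delta,\qquad d\delta>Nq,\qquad w(q,\delta)>N(q-1).$$
Then there is a null subspace $\Pi'$ of dimension $q'$, with $2\le q'<q$ and $\delta(\Pi')\ge\delta-N(q-q')$.
\end{lemma}

\begin{proof}
Put $\Dcal=\Dcal(\Pi)$. As $c_N=\delta$, we have $Z_N=\{F:F|_{W_q}\in\Dcal\}$. So $\Zcal_N$ maps onto
$$\{(F,T)\in V_N\times\mathrm{Gr}(q,W_N):F|_T\in\Dcal\}.$$
Let $S$ be a smooth projective model over $k_N$ of the generic fibre of this variety, with a morphism to the Grassmannian. Its dimension is $q(N-q)-\delta>0$, and by Lemma \ref{LemmaBasic}(a) it is not of general type.

Let $\Pcal\subseteq W_N\otimes\Ocal_S$ be the tautological bundle, so that $\sigma=-c_1(\Pcal)$ is big. Let $\Ncal\subseteq\Sym^d\Pcal\subseteq V_N^\vee\otimes\Ocal_S$ be the saturated subsheaf whose generic fibre is the conormal space of $\Dcal$ at $F|_T$. This generic fibre is $\Lambda$, and Lemma \ref{LemmaAdj} gives
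\begin{equation}\label{EqK}
K_S\ge-N\sigma-c_1(\Ncal).
\end{equation}
Since $K_S$ is not big, there is a non-zero movable curve class $\alpha$ with $K_S\cdot\alpha\le0$ \cite{BDPP}. Summing its conjugates, we may take it Galois invariant. Note that $\sigma\cdot\alpha>0$.

For slopes with respect to a movable class, Harder--Narasimhan filtrations exist and are unique, and reflexive tensor products of semistable sheaves are semistable \cite{GKP}. Let $0=\Pcal_0\subset\dots\subset\Pcal_l=\Pcal$ be the Harder--Narasimhan filtration; by uniqueness it is defined over $k_N$. Let $q_i$ be the rank of $\Pcal_i$ and let $-\eta_i$ be the slope of $\Pcal_i/\Pcal_{i-1}$. Then $0\le\eta_1<\dots<\eta_l$ and
$$\sigma\cdot\alpha=q\eta_1+\sum_{0<i<l}(q-q_i)(\eta_{i+1}-\eta_i).$$

Choose a basis of the generic fibre of $\Pcal$ adapted to the filtration, and give weight $\eta_i$ to the basis vectors in $\Pcal_i$ but not in $\Pcal_{i-1}$. This filters $\bigwedge^\delta\Sym^d\Pcal$ by weight. Outside codimension $2$, the graded piece of weight $\eta$ is semistable of slope $-\eta$. The sheaf $\det\Ncal$ maps non-trivially to the piece given by the largest weight of a non-zero Pl\"ucker coordinate of $\Ncal$. So $-c_1(\Ncal)\cdot\alpha$ is at least the weight of any non-zero Pl\"ucker coordinate.

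Order the monomials lexicographically, later basis vectors being larger. The $\delta$ leading monomials of the generic fibre of $\Ncal$ index a non-zero Pl\"ucker coordinate. Let $w_i$ be their total degree in the basis vectors outside $\Pcal_i$, and let $\delta_i$ be the rank of $\Ncal\cap\Sym^d\Pcal_i$. Exactly $\delta_i$ of these monomials lie in $\Sym^d\Pcal_i$, so $w_i\ge\delta-\delta_i$. If $q_i=1$, then also $w_i\ge w(q,\delta)$. From \eqref{EqK} we get
$$0\ \ge\ K_S\cdot\alpha\ \ge\ (d\delta-Nq)\eta_1+\sum_{0<i<l}\big(w_i-N(q-q_i)\big)(\eta_{i+1}-\eta_i).$$
If $l=1$ then $\eta_1>0$, which is impossible. Hence $w_i\le N(q-q_i)$ for some $0<i<l$. For this $i$ we have $2\le q_i<q$ and $\delta_i\ge\delta-N(q-q_i)$.

It remains to turn $\Pcal_i$ into a null subspace. The field $k(\Zcal_N)$ contains $k_N(S)$ and is a purely transcendental extension $k(\Dcal)(z)$ of $k(\Dcal)$. In the tautological frame on $\Zcal_N$, the sheaf $\Pcal_i$ gives a subspace of $k(\Dcal)(z)^q$. Embed $k(\Dcal)$ in $M$ by means of $f_v$, and identify $M(z)^q$ with $\Pi\otimes M(z)$ by means of $v$. We obtain a null subspace $\Pi'$ of dimension $q'=q_i$.

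Extend a generic basis of $\Pi'$ to a basis $v'$ of $\Pi$. Then $f_{v'}$ is a $\GL_q$-translate of $f_v$. So it is a smooth point of $\Dcal$, and the conormal space there meets $\Sym^dW_{q'}$ in dimension $\delta_i$. The derivatives of $f_{v'}$ by the $k$-derivations of its field of definition are tangent to $\Dcal$. Their restrictions to $W_{q'}$ span the tangent space of $\Dcal(\Pi')$ at its generic point. Therefore $\delta(\Pi')\ge\delta_i$.
\end{proof}

\begin{proposition}\label{PropDelta}
Suppose that $d\ge n+7R^2$. Every null subspace $\Pi$ of dimension $q\ge2$ satisfies
$$\delta(\Pi)<(n+7R^2)(q-2)+5R^2.$$
\end{proposition}

\begin{proof}
Suppose not. For $0\le i\le R$ put $x_i=n+2R^2+i(4R+1)\le n+7R^2$. Among the null subspaces of dimension at least $2$, choose one maximizing $\delta-x_i(q-2)$; only finitely many pairs $(q,\delta)$ occur. The maximum is at least $5R^2$. By Lemma \ref{LemmaBasic}(c), the maximizer satisfies
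$$0\le q(n-q)-\delta<2n-(x_i-n)(q-2).$$
Hence $q(n-q)-\delta<2n$ and $2\le q\le R+1$.

The dimension of the maximizer is non-increasing in $i$, so it is the same for two consecutive indices. Thus one subspace $\Pi$ is a maximizer for both $x_i$ and $x_{i+1}$. Take a generic basis of $\Pi$, and put $N=x_i+4R=x_{i+1}-1$.

If $c_N>\delta$, then Lemma \ref{LemmaUp} gives $\Pi'$ of dimension $q+u$ with $\delta(\Pi')>\delta+u(N-4R)=\delta+ux_i$. This contradicts maximality for $x_i$.

So $c_N=\delta$. We have $\delta\ge N(q-2)+5R^2>q$ and $d>N$, whence $d\delta>Nq$. If $q=2$, then $w(q,\delta)=\delta(\delta-1)/2\ge10R^4>N$. If $q\ge3$, then $w(q,\delta)\ge2\delta-q-1>2N(q-2)\ge N(q-1)$. Lemma \ref{LemmaDown} now gives $\Pi'$ of dimension $q'\ge2$ with $\delta(\Pi')>\delta-x_{i+1}(q-q')$. This contradicts maximality for $x_{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmGeneric}]
(i) Let $P\in M^n$ be a non-trivial zero of $f$. Suppose first that $d\ge2n-3$. Then all positive-dimensional subvarieties of the hypersurface $f=0$ over $\overline{k_n}$ are of general type. This is clear for $n\le3$, and it is due to Xu \cite{Xu} for $n=4$ and to Ein and Voisin \cite{Ein,Voisin} for $n\ge5$. Since $M/k_n$ is null, the projective point $[P]$ is $k_n$-rational. By the Lang--Nishimura lemma, every form of degree $d$ in $n$ variables over $k(t)$ then has a non-trivial zero. This fails for $\sum_it^ix_i^d$, whose non-zero terms have distinct valuations at $t=0$.

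Suppose next that $d\ge n+9R^2$. Take a generic basis of the line $MP$, and put $N=n+7R^2+2R<d$. We have $c_N\ge1$. If $c_N=1$, then $\Zcal_N$ dominates the universal hypersurface in $\Pro^{N-1}$, whose generic fibre is of general type. This contradicts Lemma \ref{LemmaBasic}(a), so $c_N\ge2$. Lemma \ref{LemmaUp} gives a null subspace of dimension $1+u$ with $\delta\ge2+u(n+7R^2)$. This is impossible for $u=0$ because $\dim V_1=1$, and for $u\ge1$ by Proposition \ref{PropDelta}.

(ii) The hypothesis of (i) holds, and this settles the case where $P$ and $Q$ are linearly dependent. Suppose that they are independent. Multiply both by one new variable, and consider the null frame $v=(P,Q)$. Then $c_n\le2n-1$ by Lemma \ref{LemmaBasic}(b). We claim that
\begin{equation}\label{EqColl}
d\le2N+2c_N\qquad\text{for all }N>n.
\end{equation}

The image of $\Zcal_N$ in $V_N\times\Pro^{2N-1}$ has codimension $c\le c_N$. Let $S$ be a smooth projective model of its generic fibre over $V_N$, with a morphism to $\Pro^{2N-1}$. It has positive dimension and is not of general type. Let $A$ be the hyperplane class on $S$, which is big. Write $F$ for the generic form on $W_N$ and $[p:p']$ for the coordinates, so that $F(p)=F(p')$ on $S$. By (i), this common value is not identically zero.

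The functional $\lambda(G)=G(p)-G(p')$ defines a map $\Ocal(-dA)\to V_N^\vee\otimes\Ocal_S$. Its image lies in $\Lambda$, as one sees by differentiating $F(p)=F(p')$. Put $\mu=p_1p'_2-p_2p'_1\ne0$. For every $i$ we have
$$p_i^{d-1}\mu=p'_2\,\lambda(x_i^{d-1}x_1)-p'_1\,\lambda(x_i^{d-1}x_2),\qquad (p'_i)^{d-1}\mu=p_2\,\lambda(x_i^{d-1}x_1)-p_1\,\lambda(x_i^{d-1}x_2).$$
So the divisor of zeros of $\lambda$ is bounded by that of $\mu$, and the saturation $\Ncal$ of the image satisfies $-c_1(\Ncal)\ge(d-2)A$. The kernel of $\lambda$ is generically spanned by $F$ and by the forms
$$(p_ix_j-p_jx_i)(p'_ax_b-p'_bx_a)G\qquad\text{with }\deg G=d-2.$$
Hence $\Mcal(2A)$ is generically generated by global sections. Lemma \ref{LemmaAdj} gives $K_S\ge(d-2N-2c)A$, which proves \eqref{EqColl}.

Taking $N=n+1$ we get $d\le6n$, so we must have $d\ge2n+30R^2$. Now take $N=n+7R^2+2R+2$. Then \eqref{EqColl} gives $c_N\ge8R^2-2R-2\ge5R^2+4$. Lemma \ref{LemmaUp} yields a null subspace of dimension $2+u$ with $\delta\ge5R^2+u(n+7R^2)$. This contradicts Proposition \ref{PropDelta}.
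\end{proof}

\section{Arithmetic results}\label{SecArith}

In this section we assume (BL). Let $k^*$ be the ultrapower of $k$ with respect to a non-principal ultrafilter on the positive integers. The following lemma restates the uniformity principle of \cite{CHM,AV}.

\begin{lemma}\label{LemmaUltra}
If $S$ is a variety of general type over $k^*$, then $S(k^*)$ is not Zariski dense in $S$.
\end{lemma}

\begin{proof}
We may assume that $S$ is smooth and projective. It comes from the generic fibre of a smooth family $\mathscr S\to T$ of varieties of general type, where $T$ is a variety over $k$ with $k(T)\subseteq k^*$. By Abramovich's theorem \cite{Abramovich}, some fibred power $\mathscr S^j_T$ dominates a variety of general type over $\bar k$. By (BL), its $k$-rational points lie in a proper closed subset, and hence so do its $k^*$-rational points. Since $S^j\to\mathscr S^j_T$ is dominant, $S(k^*)^j$ is not dense in $S^j$.
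\end{proof}

\begin{proposition}\label{PropSparse}
Let $\pi:Y\to\A^m$ be a morphism of varieties over $k$ whose generic fibre is a variety of general type. There is a dense open set $Y^\circ\subseteq Y$ such that $\pi(Y^\circ(k))\cap O_k^m$ is sparse.
\end{proposition}

\begin{proof}
We may assume that $Y(k)$ is dense. Then, by (BL), $Y_{\bar k}$ dominates no variety of general type. The statement is birational, so we may replace $\pi$ by a model $Y\to\Pro^m$ as in Section \ref{SecMoving}. Let $D$ be given by Theorem \ref{ThmPull}. For $a=(a_0,\dots,a_D)\in(k^m)^{D+1}$ put $\tau_a(t)=\sum_ja_jt^j$.

We claim that there are a dense open set $Y^\circ$, a non-zero polynomial $\Theta$ over $k$ and a constant $C$ such that
\begin{equation}\label{EqUniform}
\#\{t\in k:\ \tau_a(t)\in\pi(Y^\circ(k))\}\le C\qquad\text{whenever }\Theta(a)\ne0.
\end{equation}
Suppose not. Enumerate the proper closed subsets of $Y$ and the non-zero polynomials over $k$. For each $i$, take a counterexample to \eqref{EqUniform} in which $C=i$, the set $Y^\circ$ avoids the first $i$ closed subsets, and $\Theta$ is the product of the first $i$ polynomials.

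In the ultrapower we obtain a tuple $a$ with entries algebraically independent over $k$. We also obtain infinitely many points $(y_j,t_j)\in Y(k^*)\times k^*$ with $\pi(y_j)=\tau_a(t_j)$, each $y_j$ lying over the generic point of $Y$. Let $S$ be a positive-dimensional component of the Zariski closure of these points. Then $S(k^*)$ is dense in $S$, so $S$ is geometrically integral, and $S\to Y$ is dominant. By Theorem \ref{ThmPull}, $S$ is of general type. This contradicts Lemma \ref{LemmaUltra} and proves the claim.

Fix $a_1,\dots,a_D\in O_k^m$ such that $\Theta$ is non-zero as a polynomial in $a_0$. Put $s=m[k:\Q]$ and $T=\lfloor B^{1/D}\rfloor$. Let $\nu$ be the number of $u\in\pi(Y^\circ(k))\cap O_k^m$ of norm at most $B$. For each such $u$ and each integer $1\le t\le T$, there is a unique $a_0\in O_k^m$ with $\tau_a(t)=u$, and it has norm $O(B)$. There are $O(B^s)$ possible values of $a_0$, and $\Theta$ vanishes at $O(B^{s-1})$ of them. Counting the pairs $(u,t)$ by means of \eqref{EqUniform} gives
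$$\nu T\ll B^s+TB^{s-1}.$$
Therefore $\nu\ll B^{s-1/D}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
The hypothesis passes to subschemes of $Y$, and finite unions of sparse sets are sparse. By noetherian induction, we may assume that $Y$ is integral, and it suffices to find a dense open set $Y^\circ$ with $\pi(Y^\circ(k))\cap O_k^m$ sparse. This is clear if $\pi$ is not dominant. If $\pi$ is dominant, then the generic fibre has a point over $k(Y)$, so $k(Y)/k(\A^m)$ is not null. There are two cases.

If $k(\A^m)$ is not algebraically closed in $k(Y)$, then $\pi(Y^\circ(k))$ is a thin set for a suitable $Y^\circ$. The integral points of a thin set form a sparse set, by S.\,D.~Cohen's theorem \cite[\S13.1]{Serre}.

Otherwise, $Y$ has a dominant rational map over $\A^m$ to a variety whose generic fibre is of general type, and we apply Proposition \ref{PropSparse} to that variety.
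\end{proof}

\section{Applications}\label{SecApp}

\begin{proof}[Proof of Theorem \ref{ThmInj}]
Let $Y\subseteq V_n\times\A^n\times\A^n$ be defined by $F(P)=F(Q)$, with the closed subset $\bigcup_{\zeta^d=1}\{P=\zeta Q\}$ removed. By Theorem \ref{ThmGeneric}(ii), the projection $Y\to V_n$ satisfies the hypothesis of Theorem \ref{ThmMain}. This gives (i). For (ii), apply (i) to the homogenization and to points whose last coordinate is $1$, which forces $\zeta=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmZagier}]
Let $\gamma$ be a variable, let $M/k(\gamma)$ be null, and suppose that $x^d+\gamma y^d=z^d+\gamma w^d$ with $x,y,z,w\in M$ not all zero. By Theorem \ref{ThmMain}, it suffices to show that $(x,y)=(z,w)$.

The equation defines a surface of general type in $\Pro^3$. So the closure of $[x:y:z:w]$ over $k(\gamma)$ is a rational point or a curve of geometric genus at most $1$. Let $\theta^d=\gamma$, and consider the point $\xi=[x:\theta y:z:\theta w]$ of the Fermat surface $x_0^d+x_1^d=x_2^d+x_3^d$. As in \cite{Pasten}, we use Hayman's theorem \cite{Hayman}: for $d\ge9$, every entire curve on this surface lies in one of the lines on which a two-term subsum vanishes. In particular, these lines are its only curves of genus at most $1$ over $\overline{k(\gamma)}$, a field that embeds in $\C$.

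In the case of a curve, it follows that $\xi$ lies on one of these lines. In the case of a rational point, $\xi$ is a morphism from the $\theta$-line to the Fermat surface. If it is non-constant, its image is one of the lines. If it is constant, then $x=z=0$ or $y=w=0$, and again $\xi$ lies on one of the lines.

Neither $\gamma$ nor $-\gamma$ is a $d$-th power in $M$, so the only possibility is $x^d=z^d$ and $y^d=w^d$. Since $k$ is algebraically closed in $M$, we conclude that $x=z$ and $y=w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmZeros}]
By Theorem \ref{ThmGeneric}(i), we can apply Theorem \ref{ThmMain} to the universal hypersurface in $V_n\times\Pro^{n-1}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CoroCurves}]
By Faltings' theorem over finitely generated fields, $\pi$ has finitely many rational sections. A point of the generic fibre over a null extension cannot lie over its generic point, nor over a closed point of degree greater than $1$. So it is one of these sections. Apply Theorem \ref{ThmMain} to the complement of their closures, and discard the sparse set of those $u$ at which some section is undefined.
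\end{proof}

\begin{thebibliography}{99}

\bibitem{Abramovich} D. Abramovich, \emph{A high fibered power of a family of varieties of general type dominates a variety of general type}. Invent. Math. 128 (1997), 481--494.

\bibitem{AV} D. Abramovich, J. F. Voloch, \emph{Lang's conjectures, fibered powers, and uniformity}. New York J. Math. 2 (1996), 20--34.

\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}. J. Algebraic Geom. 22 (2013), 201--248.

\bibitem{Bresciani} G. Bresciani, \emph{A higher dimensional Hilbert irreducibility theorem}. arXiv:2101.01090.

\bibitem{BLS} T. Browning, P. Le Boudec, W. Sawin, \emph{The Hasse principle for random Fano hypersurfaces}. Ann. of Math. 197 (2023), 1115--1203.

\bibitem{CP} J. Cao, M. P\u aun, \emph{Kodaira dimension of algebraic fiber spaces over abelian varieties}. Invent. Math. 207 (2017), 345--387.

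\bibitem{CHM} L. Caporaso, J. Harris, B. Mazur, \emph{Uniformity of rational points}. J. Amer. Math. Soc. 10 (1997), 1--35.

\bibitem{Clemens} H. Clemens, \emph{Curves on generic hypersurfaces}. Ann. Sci. \'Ecole Norm. Sup. 19 (1986), 629--636.

\bibitem{Cornelissen} G. Cornelissen, \emph{Stockage diophantien et hypoth\`ese $abc$ g\'en\'eralis\'ee}. C. R. Acad. Sci. Paris S\'er. I 328 (1999), 3--8.

\bibitem{CR} I. Coskun, E. Riedl, \emph{Clustered families and applications to Lang-type conjectures}. arXiv:2010.11301.

\bibitem{Desai} A. Desai, \emph{On rational distance sets in Euclidean space}. arXiv:2612.20755.

\bibitem{Ein} L. Ein, \emph{Subvarieties of generic complete intersections}. Invent. Math. 94 (1988), 163--169; II, Math. Ann. 289 (1991), 465--471.

\bibitem{GKP} D. Greb, S. Kebekus, T. Peternell, \emph{Movable curves and semistable sheaves}. Int. Math. Res. Not. (2016), 536--570.

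\bibitem{HPS} C. Hacon, M. Popa, C. Schnell, \emph{Algebraic fiber spaces over abelian varieties: around a recent theorem by Cao and P\u aun}. arXiv:1611.08768.

\bibitem{Hayman} W. K. Hayman, \emph{Waring's Problem f\"ur analytische Funktionen}. Bayer. Akad. Wiss. Math.-Natur. Kl. Sitzungsber. 1984 (1985), 1--13.

\bibitem{OpenAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}. Preprint, 11 December 2026, as cited in \cite{Desai}.

\bibitem{Pasten} H. Pasten, \emph{Bivariate polynomial injections and elliptic curves}. arXiv:1811.02416.

\bibitem{Poonen} B. Poonen, \emph{Multivariable polynomial injections on rational numbers}. Acta Arith. 145 (2010), 123--127.

\bibitem{PS} B. Poonen, M. Stoll, \emph{Most odd degree hyperelliptic curves have only one rational point}. Ann. of Math. 180 (2014), 1137--1166.

\bibitem{PV} B. Poonen, J. F. Voloch, \emph{Random Diophantine equations}. In: Arithmetic of higher-dimensional algebraic varieties, Progr. Math. 226, Birkh\"auser, 2004, 175--184.

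\bibitem{RY} E. Riedl, D. Yang, \emph{Applications of a Grassmannian technique in hypersurfaces}. arXiv:1806.02364.

\bibitem{Serre} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}. Third edition, Vieweg, 1997.

\bibitem{Voisin} C. Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}. J. Differential Geom. 44 (1996), 200--213; correction, 49 (1998), 601--611.

\bibitem{Xu} G. Xu, \emph{Subvarieties of general hypersurfaces in projective space}. J. Differential Geom. 39 (1994), 139--172.

\end{thebibliography}

\end{document}
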